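\documentclass[reqno,11pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amssymb}
\usepackage[shortlabels]{enumitem}
\usepackage{hyperref}

\DeclareMathOperator{\Op}{Op}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Real}{Re}
\DeclareMathOperator{\Imag}{Im}
\DeclareMathOperator{\tr}{tr}
\newcommand{\cH}{\mathcal H}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\cA}{\mathcal A}
\newcommand{\cD}{\mathcal D}
\newcommand{\cN}{\mathcal N}
\newcommand{\fk}{\mathfrak F}
\newcommand{\HS}{\mathrm{HS}}
\newcommand{\hc}{\mathrm{h.c.}}

\newtheorem{thm}{Theorem}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}

\title[Second quantization for chaotic dynamics]{Second quantization for chaotic dynamics:\\ backward-stable quantum simulation in polynomial time}
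\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that chaos does not prevent efficient quantum simulation of nonlinear dynamics when accuracy is measured by backward error. For three classes of polynomial differential equations in $N$ variables, we construct a circuit of size $\mathrm{poly}(T,1/\delta)\log N$ that outputs amplitude encodings of a $\delta$-pseudo-orbit of length $T$. The classes are systems with an energy balance, systems with an accessible adjoint model (including sparse systems of bounded connectivity), and damped or undamped Hamiltonian systems. The nonlinearity need not be weak, and no stability is assumed. The proof constructs Lindblad generators on a symmetric Fock space whose solutions stay close to mixtures of Gaussian states far beyond the Ehrenfest time, with constants independent of $N$. For systems with an energy balance that are randomly forced on their determining modes, the same method approximates the law of the solution in polynomial time. It also follows that computation by polynomial Hamiltonian nonlinear Schr\"odinger equations has exactly the power of $\mathsf{BQP}$ if it must tolerate worst-case errors of inverse polynomial size.
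\end{abstract}

\maketitle

\section{Introduction}
\label{sec:intro}

Since the work of Koopman \cite{Koopman}, linear operators on Hilbert space have served as representations of nonlinear dynamics. Quantum computing has given this subject a quantitative goal. A vector in $\mathbb R^N$ can be stored in the amplitudes of about $\log N$ qubits, and one would like to evolve it under a nonlinear equation $\dot x=V(x)$ at a cost polynomial in $\log N$ and in the time $T$.

Tensor products turn polynomial nonlinearities into linear maps, so Fock spaces are a natural setting for this problem \cite{LO,Lloyd,Liu}. Giannakis et al.\ \cite{Source} developed a second-quantization framework aimed at chaotic flows such as the Lorenz~63 system. They proved that it converges, and left gate-based algorithms for future work.

For chaotic systems there is a well-known obstacle. Nonlinear flows separate nearby states exponentially fast, and linear quantum evolution cannot. As a result, preparing the solution $x(T)$ can require $e^{cT}$ operations \cite{CY,Liu,Lewis,Ameri}. Known algorithms of polynomial cost avoid the obstacle by restricting the nonlinearity, or by adding strong noise to every coordinate.

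Classical simulations of chaos do not compute $x(T)$ either. They compute a \emph{pseudo-orbit}, that is, an exact solution of a slightly perturbed equation. The lower bounds above do not exclude an efficient quantum algorithm for this task. The classical method of taking small steps does not supply one, however, because each nonlinear step consumes several copies of the current state, and copies cannot be cloned. This paper gives such an algorithm.

\subsection{Our contributions}

Our main result, Theorem~\ref{thm:main}, states that a quantum computer can sample a $\delta$-pseudo-orbit at cost $\mathrm{poly}(T,1/\delta)\log N$, for the three classes of systems defined in Section~\ref{sec:system}. Theorem~\ref{thm:forced} treats randomly forced systems, for which we approximate the law of the solution itself, and hence the Koopman evolution of observables. Corollary~\ref{cor:bqp} shows that predictions which are robust to small errors can be made in $\mathsf{BQP}$. For Hamiltonian nonlinearities and worst-case errors, this answers a question of Aaronson \cite{Aaronson} on whether nonlinear quantum mechanics keeps its computational power in the presence of error.

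The proofs have four main elements.
\begin{itemize}
\item The antiholomorphic derivative of a polynomial map with bounded coefficient tensors is Hilbert--Schmidt. This derivative governs the creation of particle pairs, and the bound is the reason our estimates do not depend on $N$.
\item For Hamiltonian systems, weak particle loss keeps the squeezing of Gaussian states bounded. Errors then accumulate linearly in time, since quantum channels contract the trace norm.
\item A real chaotic system is unstable in imaginary directions, and complex conjugation is not a quantum operation. We compare two complex extensions of the vector field, and use their difference in a jump operator that holds the state on $\mathbb R^N$.
\item For systems without an energy balance, we apply the method to a gradient flow on the space of whole trajectories.
\end{itemize}

\subsection{Plan of the paper}

Section~\ref{sec:prelims} defines the systems and the input model, and Section~\ref{sec:previous} reviews earlier work. Section~\ref{sec:framework} describes the construction and states the results. The Fock space estimates are in Section~\ref{sec:embedding}, and the circuits and remaining proofs in Section~\ref{sec:proofs}. Section~\ref{sec:examples} gives examples, and Section~\ref{sec:discussion} discusses limitations.

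\section{Preliminaries and notation}
\label{sec:prelims}

\subsection{Notation and input model}

Let $\cH=\mathbb C^N$, $N\geq2$, with inner product conjugate-linear in the first argument. We write $\|\cdot\|$, $\|\cdot\|_\HS$ and $\|\cdot\|_1$ for the operator, Hilbert--Schmidt and trace norms. We fix a bound $d$ on the degrees of the given polynomials. Constants $C,c>0$, and the polynomials denoted by $\mathrm{poly}$, depend only on $d$.

A \emph{polynomial map} from $\cH$ to a finite-dimensional Hilbert space $\cK$ has the form
\[
A(x)=\sum_{p,q}\bigl(I_\cK\otimes\langle x|^{\otimes q}\bigr)A_{pq}\,x^{\otimes p},
\qquad A_{pq}\colon\cH^{\otimes p}\to\cK\otimes\cH^{\otimes q}.
\]
The $(p,q)$ term has degree $p+q$. We call $A$ \emph{holomorphic} if only $q=0$ occurs, and \emph{real} if it is holomorphic and its coefficients are real matrices. Derivatives are defined by
\[
A(x+v)=A(x)+\partial A(x)v+\bar\partial A(x)\bar v+O(\|v\|^2).
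\]
For holomorphic $A$ we write $DA=\partial A$. For scalar $A$ we regard $\bar\partial A(x)$ as a vector in $\cH$.

A \emph{block encoding} of a matrix $B$ with normalization $\beta$ is a unitary that has $B/\beta$ as a designated block. We call $A$ \emph{accessible} if its degree is at most $C$ and each $A_{pq}$ has a block encoding on $O(\log N)$ qubits with normalization at most $C$. A \emph{query} is a controlled use of one of the given block encodings or of its inverse. Circuits consist of queries, one- and two-qubit gates, and measurements. Sparse matrices with computable entries have efficient block encodings \cite{GSLW}, so after a rescaling of time this model contains the sparse model of \cite{Liu}.

Products, tensor products and linear combinations of block-encoded matrices are block encoded, with the product or the weighted sum of the normalizations \cite{GSLW}. Hence sums and inner products of accessible maps are accessible, as are compositions of holomorphic ones. The same holds for $\bar\partial A$, viewed as a map into $\cK\otimes\cH$, since its coefficients are the $A_{pq}$ followed by sums of permutations of tensor factors. The norm of $\cK\otimes\cH$ is the Hilbert--Schmidt norm, so every accessible $A$ satisfies
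\begin{equation}
\label{eq:hs}
\|A(x)\|+\|\partial A(x)\|+\|\bar\partial A(x)\|_\HS\leq C,\qquad \|x\|\leq4.
\end{equation}

We encode $x\in\cH$ by the pure state
\[
\rho_x=|\hat x\rangle\langle\hat x|,\qquad \hat x=\frac{(1,x)}{\sqrt{1+\|x\|^2}}\in\mathbb C\oplus\cH .
\]
This state determines $x$, and a measurement converts it to $x/\|x\|$ with probability $\|x\|^2/(1+\|x\|^2)$.

\subsection{Dynamical system}
\label{sec:system}

We consider $\dot x=V(x)$, $x(0)=x_0$, on $[0,T]$, where $T$ is a positive integer and the constant map $x_0$ is accessible. The field belongs to one of three classes.
\begin{enumerate}[label=(V\arabic*)]
\item \emph{Energy balance.} The state space is $\mathbb R^N$. The field $V$ and a second map $\Psi$ are real and accessible, and $\langle x,V(x)\rangle+\|\Psi(x)\|^2$ is an affine function on $\mathbb R^N$.
\item \emph{Adjoint model.} The state space is $\mathbb R^N$. The field $V$ and the map $(x,y)\mapsto DV(x)^\top y$ are real and accessible.
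\item \emph{Damped Hamiltonian.} The state space is $\mathbb C^N$, and $V=-\bar\partial(iH+\|\Psi\|^2)$. Here $H$ is real-valued, $\Psi$ is holomorphic, and both are accessible.
\end{enumerate}
The choice $\Psi=0$ is allowed. All coefficients may depend on time, provided that they are constant on each interval $[k,k+1)$. We suppress this dependence in the notation.

\begin{defn}
A \emph{$\delta$-orbit} on $[0,t_*]$ is a continuous path $X$ in the state space with
\[
\Bigl\|X_t-x_0-\int_0^tV(X_s)\,ds\Bigr\|\leq\delta,\qquad 0\leq t\leq t_* .
\]
\end{defn}

Our only assumption on the behavior of the system is boundedness:
\begin{equation}
\label{eq:bounded}
\text{every $\delta$-orbit on an interval $[0,t_*]\subseteq[0,T]$ lies in the closed unit ball.}
\end{equation}
Other radii reduce to this one by scaling, at a cost polynomial in the radius. For example, \eqref{eq:bounded} holds if $\|x_0\|\leq1/2$, $\delta\leq c/T$, and $\Real\langle x,V(x)\rangle\leq0$ for $\|x\|\geq1/2$. Indeed, while $X$ is in the unit ball, the norm of $x_0+\int_0^tV(X_s)\,ds$ grows at rate at most $C\delta$ whenever it exceeds $1/2$.

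\section{Background and previous work}
\label{sec:previous}

\subsection{Linear embeddings}

The algorithm of Leyton and Osborne \cite{LO} has cost exponential in the number of time steps. Liu et al.\ \cite{Liu} obtained polynomial cost by Carleman linearization, for quadratic systems in which dissipation dominates nonlinearity and forcing. Other convergence conditions are given in \cite{WWL,Jennings}. Lloyd et al.\ \cite{Lloyd} proposed a mean-field simulation with $n$ interacting copies. For unstable dynamics, the usual mean-field approximation \cite{Hepp} is limited to the Ehrenfest time, of order $\log n$.

Koopman--von Neumann discretizations \cite{Joseph} allow any nonlinearity, but use a number of qubits at least proportional to $N$. The Fock space schemes of \cite{Source,GM} are proved to converge, without bounds on circuit size. Lindblad encodings of diffusions are studied in \cite{WuLi}.

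\subsection{Lower bounds and noisy systems}

Exponential lower bounds for exact orbits \cite{CY,Liu,Lewis,Ameri} rest on the state discrimination idea of Abrams and Lloyd \cite{AL}. The strongest positive results we know for strongly nonlinear systems are those of Bravyi et al.\ \cite{B1,B2,B3}. The paper \cite{B3} treats sparse homogeneous quadratic fields that preserve both norm and volume. It shows that the noiseless problem is $\mathsf{PP}$-hard. With Gaussian noise in every coordinate, of initial variance $p$ and rate $q$, it estimates first and second moments in time
\[
\mathrm{poly}(T,\log N,\varepsilon^{-1},p^{-1},q^{-1})\,\exp(2\|x_0\|^2/p).
\]
This is polynomial in $\log N$ only if $p\gtrsim\|x_0\|^2/\log\log N$, and the initial perturbation then has norm at least of order $\|x_0\|\sqrt{N/\log\log N}$. These fields belong to class (V1). For them, Theorem~\ref{thm:main} needs only a perturbation of total size $1/\mathrm{poly}(\log N)$. Our perturbation is chosen by the algorithm, so the two simulation problems are not identical.

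\subsection{Classical limits beyond the Ehrenfest time}

The closest precursor of our analysis is the work of Hern\'andez, Ranard and Riedel \cite{HRR}; see also \cite{GZ}. They approximate a Lindblad evolution by a mixture of squeezed Gaussian states and bound the error by Duhamel's principle. We take this strategy from them. Their theorem assumes nondegenerate diffusion, and its constants depend on the dimension, which for us is exponentially large. Gaussian mixtures for decohering Bose gases were proposed on physical grounds in \cite{Wouters}, and the diffusion in Proposition~\ref{prop:complex} is a Gaussian form of quantum state diffusion \cite{GP}. To our knowledge, the dimension-free estimates, the generator \eqref{eq:lreal} for real systems, and the resulting algorithms are new.

\section{Second quantization framework}
\label{sec:framework}

\subsection{Fock space}

Let $\fk=\bigoplus_{m\geq0}\cH^{\vee m}$ be the symmetric Fock space, with vacuum $\Omega$, annihilation operators $a_1,\ldots,a_N$, and number operator $\cN$. Put
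\[
a^*(v)=\sum_iv_ia_i^*,\qquad a(v)=\sum_i\bar v_ia_i,\qquad Q(v)=a^*(v)-a(v).
\]
For a matrix $S$ we write $a^*Sa^*=\sum_{ij}S_{ij}a_i^*a_j^*$, and similarly $a^*Sa$ and $aSa$. Unbounded operators will be applied only to vectors in the domain of every power of $\cN$.

Fix a large integer $n$. For a polynomial map $A$, define $\Op(A)\colon\fk\to\cK\otimes\fk$ by substituting $n^{-1/2}a_i$ for $x_i$ and $n^{-1/2}a_i^*$ for $\bar x_i$, with creation operators on the left. The $(p,q)$ term acts on $\cH^{\vee m}$, $m\geq p$, as
\begin{equation}
\label{eq:op}
c_m\,(I_\cK\otimes\Sym_{m-p+q})(A_{pq}\otimes I),\qquad
c_m=\frac{\sqrt{m!\,(m-p+q)!}}{n^{(p+q)/2}\,(m-p)!}\leq\Bigl(\frac{m+q}{n}\Bigr)^{(p+q)/2},
\end{equation}
where $\Sym_k$ is the projection onto symmetric tensors. The Weyl operators $W_x=e^{\sqrt nQ(x)}$ satisfy $W_x^*\Op(A)W_x=\Op(A(x+\cdot))$.

For a complex symmetric matrix $Z$ with $\|Z\|<1$, let $\psi_Z$ be the normalization of $e^{a^*Za^*/2}\Omega$. We represent a classical state $x$ by the Gaussian states
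\[
\psi_{x,Z}=W_x\psi_Z,\qquad G_{x,Z}=|\psi_{x,Z}\rangle\langle\psi_{x,Z}|.
\]
The coherent states $\psi_{x,0}$ play the role of the Fock space feature vectors in \cite{Source}.

\subsection{Lindblad generators}

For $L\colon\fk\to\cK\otimes\fk$ with components $L_k$, set
\[
\cD[L]G=\sum_kL_kGL_k^*-\tfrac12(L^*LG+GL^*L).
\]
Let $\gamma\in(0,1]$ be a loss rate. For class (V3) we use
\begin{equation}
\label{eq:lcomplex}
\cL=-in[\Op(H),\,\cdot\,]+n\,\cD[\Op(\Lambda)],\qquad \Lambda(x)=\bigl(\sqrt2\,\Psi(x),\sqrt\gamma\,x\bigr).
\end{equation}

Next, call a field on $\mathbb R^N$ \emph{structured} if
\begin{equation}
\label{eq:structured}
V(x)=P(x)-DP(x)^\top x-D\Psi(x)^\top\Psi(x),\qquad x\in\mathbb R^N,
\end{equation}
where $V$, $P$ and $\Psi$ are real and accessible. Every field of class (V1) is structured. To see this, take the gradient of the energy balance. This gives $V+DV^\top x+2D\Psi^\top\Psi=f$, with the accessible constant $f=V(0)+2D\Psi(0)^\top\Psi(0)$. Then \eqref{eq:structured} holds with $P=(V+f)/2$.

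A structured field has two accessible extensions to $\mathbb C^N$. One is the holomorphic map $V$. The other is the field $\tilde V=P-DP^*x-D\Psi^*\Psi$, which is of class (V3) with $H=-2\Imag\langle x,P(x)\rangle$. Their difference $R=V-\tilde V$ vanishes on $\mathbb R^N$. With $\hat R=\sqrt n\Op(R)$ and with $\cL$ the generator \eqref{eq:lcomplex} for $\tilde V$, define for self-adjoint $G$
\begin{equation}
\label{eq:lreal}
\cL_{\mathbb R}G=\cL G+\frac1{4\gamma}\cD[\hat R]G+\frac12\sum_i\bigl([a_i^*,\hat R_iG]+\hc\bigr).
\end{equation}
The last term is not of Lindblad form by itself. However, $\cL$ contains $\gamma\cD[a]$, and expanding the square below shows that
\begin{equation}
\label{eq:square}
\cL_{\mathbb R}=\Bigl[-in\Op(H)+\tfrac14(a^*\hat R-\hat R^*a),\,\cdot\,\Bigr]+2n\,\cD[\Op(\Psi)]+\cD\Bigl[\sqrt\gamma\,a-\frac{\hat R}{2\sqrt\gamma}\Bigr].
\end{equation}
Here $a$ is the column with components $a_i$, and $a^*\hat R=n\Op(\langle x,R(x)\rangle)$. Thus $\cL_{\mathbb R}$ is a Lindblad generator.

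\subsection{Main results}

\begin{thm}
\label{thm:main}
Let $V$ be of class \textup{(V1)}, \textup{(V2)} or \textup{(V3)}, let $\delta,\varepsilon\in(0,1)$, and assume \eqref{eq:bounded}. For any times $0\leq t_1\leq\cdots\leq t_J\leq T$ there are a random $\delta$-orbit $X$ on $[0,T]$ and a quantum circuit whose output satisfies
\[
\bigl\|\rho_{\mathrm{out}}-\mathbb E\,[\rho_{X_{t_1}}\otimes\cdots\otimes\rho_{X_{t_J}}]\bigr\|_1\leq\varepsilon .
\]
The circuit uses $\mathrm{poly}(T,J,1/\delta,1/\varepsilon)$ queries and $\mathrm{poly}(T,J,1/\delta,1/\varepsilon)\log N$ other gates. It depends on the coefficients and on $x_0$ only through the queries.
\end{thm}

The times may coincide, so one run can supply many copies of the same point of the same $\delta$-orbit. The proof is in Sections~\ref{sec:proof1} and~\ref{sec:proof2}.

For the next result, let $\Pi_r$ be the projection onto the first $r\geq1$ coordinates of $\mathbb R^N$, and let $w$ be a standard Brownian motion.

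\begin{thm}
\label{thm:forced}
Let $V$ be of class \textup{(V1)}, let $\|x_0\|\leq1$ and $\sigma\in(0,1]$, and let
\[
dY_t=V(Y_t)\,dt+\sigma\Pi_r\,dw_t,\qquad Y_0=x_0 .
\]
Suppose that for some $\lambda\geq1$ we have $\langle v,DV(x)v\rangle\leq\lambda\|\Pi_rv\|^2$ for all $v,x\in\mathbb R^N$ with $\|x\|\leq2$. Let $p_*$ be the probability that $Y$ leaves the unit ball by time $T$. Then there is a circuit of size $\mathrm{poly}(T,J,r,\lambda,1/\sigma,1/\varepsilon)\log N$ with
\[
\bigl\|\rho_{\mathrm{out}}-\mathbb E\,[\rho_{Y_{t_1}}\otimes\cdots\otimes\rho_{Y_{t_J}}]\bigr\|_1\leq\varepsilon+4p_* .
\]
\end{thm}

\begin{cor}
\label{cor:bqp}
Let a system as in Theorem~\ref{thm:main} be given by circuits for its block encodings, with $T$ and $1/\delta$ in unary. Let $O$ be the projection of $\cH$ onto the states whose first qubit is $1$. Suppose that $\langle X_T,OX_T\rangle$ is either at least $1/6$ for every $\delta$-orbit, or at most $1/12$ for every $\delta$-orbit. Deciding which is the case is a $\mathsf{BQP}$-complete promise problem.
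\end{cor}

The last statement is a form of the known lower bounds \cite{CY,Liu}. It shows that the dependence on $1/\delta$ in Theorem~\ref{thm:main} has to be a power.

\begin{prop}
\label{prop:lower}
For a norm-preserving quadratic field on $\mathbb R^2$, with $J=1$, $\varepsilon=1/10$ and $\delta=e^{-2T}/100$, the task of Theorem~\ref{thm:main} requires at least $c\,\delta^{-1/4}$ queries.
\end{prop}

These three statements are proved in Sections~\ref{sec:proof3} and~\ref{sec:proof4}.

\section{Fock space embedding of the dynamics}
\label{sec:embedding}

\subsection{Estimates for Gaussian states}

If $Z$ has singular values $s_j$, set $\nu(Z)=1+\sum_js_j^2/(1-s_j^2)$. Let $\Pi$ be the projection onto $\cN\leq10n$. The \emph{compression} of an operator $L$ is $L^\Pi=\Pi L\Pi$. Define the readout map
\[
\mathsf E\colon\fk\to(\mathbb C\oplus\cH)\otimes\fk,\qquad \mathsf E=\Op\bigl(x\mapsto(1,x)\bigr)\,(1+\cN/n)^{-1/2}.
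\]
It is an isometry, and it does not increase the particle number.

\begin{lem}
\label{lem:gauss}
Let $\|x\|\leq2$, $\nu(Z)\leq\nu\leq n$, and $n\geq C$. Consider polynomial maps whose degrees and coefficient norms are at most $C$.
\begin{enumerate}[(i)]
\item Let $S$ be a product of boundedly many operators $I\otimes\Op(A)$ and their adjoints, where the $A$ are homogeneous and their degrees add up to $k$. Then $\|S\psi_Z\|\leq C(\nu/n)^{k/2}$.
\item Replacing each operator by its compression changes $\Op(A)\psi_{x,Z}$ and $\Op(A)^*\Op(A)\psi_{x,Z}$ by at most $C(\nu/n)^3$.
\item $\|\mathsf E\psi_{x,Z}-\hat x\otimes\psi_{x,Z}\|\leq C(\nu/n)^{1/2}$.
\end{enumerate}
\end{lem}

\begin{proof}
By the Takagi factorization of $Z$, the vector $\psi_Z$ is a product of one-mode squeezed states. For $t^2=1+1/(2\nu)$ this gives
\[
\langle\psi_Z,t^{\cN}\psi_Z\rangle=\prod_j\Bigl(1-(t^2-1)\frac{s_j^2}{1-s_j^2}\Bigr)^{-1/2}\leq\sqrt2 .
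\]
Hence $\|(\cN+1)^{k/2}\psi_Z\|\leq C\nu^{k/2}$ for bounded $k$, and (i) follows from \eqref{eq:op}.

Conjugation by $W_x$ turns $\cN/n-\|x\|^2$ into $\Op(\|x+\cdot\|^2-\|x\|^2)$, whose symbol has no constant term. By (i),
\begin{equation}
\label{eq:number}
\|(\cN/n-\|x\|^2)^k\psi_{x,Z}\|\leq C(\nu/n)^{k/2}.
\end{equation}
Each difference in (ii) is a bounded sum of operators that shift the grading by a fixed amount. They vanish on $\cH^{\vee m}$ for $m\leq9n$. For $m>9n$ they have norm at most $C(m/n)^k$, for some fixed $k\geq6$, and there $m/n\leq2(m/n-\|x\|^2)$. Thus \eqref{eq:number} gives (ii).

For (iii), use $|1-\sqrt{(1+u)/(1+u_0)}|\leq|u-u_0|$ for $u,u_0\geq0$. By \eqref{eq:number}, replacing $\cN/n$ by $\|x\|^2$ in the definition of $\mathsf E$ costs $C(\nu/n)^{1/2}$. Now conjugate by $W_x$ and apply (i).
\end{proof}

\subsection{Damped Hamiltonian systems}

For a process $X$ started at $x_0$, with $\|x_0\|\leq1$, let $\tau$ be the first time at which $\|X_t\|=2$. In an expression $(\cL-\cA)G_{x,Z}$, the Lindblad generator $\cL$ acts on the operator $G_{x,Z}$, and the diffusion generator $\cA$ acts on the parameters $(x,Z)$.

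\begin{prop}
\label{prop:complex}
Let $V$ be of class \textup{(V3)}. There is a diffusion $(X_t,Z_t)$, started at $(x_0,0)$ and with generator $\cA$, such that for $t\leq\tau$:
\begin{enumerate}[(i)]
\item $dX_t=(V(X_t)-\gamma X_t/2)\,dt+dM_t$, where $M$ is a martingale whose total quadratic variation grows at rate at most $C\gamma^{-4}/n$;
\item $\nu(Z_t)\leq\nu:=C\gamma^{-3}$;
\item if $n\geq\nu$, then $\|(\cL-\cA)G_{X_t,Z_t}\|_1\leq C\nu^{3/2}n^{-1/2}$.
\end{enumerate}
\end{prop}

\begin{proof}
Put $V_\gamma=V-\gamma x/2=-\bar\partial(iH+\|\Lambda\|^2/2)$. At a point $x$ with $\|x\|\leq2$, let
\[
B=\partial V_\gamma(x),\qquad K=\bar\partial V_\gamma(x),\qquad \Gamma=D\Lambda(x).
\]
Then $K$ is symmetric, and $\|K\|_\HS\leq C$ by \eqref{eq:hs}. Moreover $B=B_0-\Gamma^*\Gamma/2$ with $B_0$ skew-adjoint, so $B+B^*\leq-\gamma$. For the standard basis $(e_k)$ of the target space of $\Lambda$, define
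\[
u_k=Z\Gamma^\top e_k,\qquad v(u)=(I-Z\bar Z)^{-1}(u+Z\bar u).
\]
The vector $v=v(u)$ solves $v-Z\bar v=u$. With independent real Brownian motions $w_k,w_k'$, the diffusion is given by the It\^o equations
\begin{align}
dX&=V_\gamma(X)\,dt+(2n)^{-1/2}\sum_k\bigl(v(u_k)\,dw_k+v(iu_k)\,dw_k'\bigr),\label{eq:sde}\\
\dot Z&=K+BZ+ZB^\top-Z\bar KZ.\label{eq:riccati}
\end{align}

\emph{Bounds on $Z$.} Write $s=\|Z\|=\max_{\|u\|=1}\Real\langle u,Z\bar u\rangle$. Any maximizer satisfies $Z\bar u=su$. The right derivative of $s$ is the maximum, over such $u$, of
\[
\Real\langle u,\dot Z\bar u\rangle=(1-s^2)\Real\langle u,K\bar u\rangle+2s\Real\langle u,Bu\rangle\leq C(1-s^2)-\gamma s .
\]
Since $s(0)=0$, it follows that $1-s^2\geq c\gamma$ up to time $\tau$. In particular, the diffusion exists up to that time. Next,
\[
\tfrac12\tfrac d{dt}\|Z\|_\HS^2\leq2\|K\|_\HS\|Z\|_\HS-\gamma\|Z\|_\HS^2,
\]
so $\|Z\|_\HS\leq C/\gamma$. These two bounds give (ii). They also give $\|v(u)\|\leq C\|u\|/\gamma$ and $\sum_k\|u_k\|^2\leq C\gamma^{-2}$, which proves (i).

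\emph{Quadratic approximation.} Conjugate everything by $W_x$, and write $\psi=\psi_Z$ and $G=|\psi\rangle\langle\psi|$. For a constant vector $b$ we have $\cD[b+L]=\cD[L]+\frac12[b^*L-L^*b,\,\cdot\,]$. Hence $\cL$ becomes
\[
[n\Op(e),\,\cdot\,]+n\,\cD[\Op(\Lambda(x+\cdot)-\Lambda(x))],\qquad
e(y)=-iH(x+y)+i\Imag\langle\Lambda(x),\Lambda(x+y)\rangle .
\]
Discard the terms of degree at least $3$ in $e$, and those of degree at least $2$ in $\Lambda(x+\cdot)$. What remains is
\[
\cL_2=\bigl[\sqrt n\,Q(V_\gamma(x))+a^*B_0a+\tfrac12(a^*Ka^*-a\bar Ka),\,\cdot\,\bigr]+\cD[\Gamma a].
\]
Each discarded contribution to $\cL G$ is $n$ times an expression of total degree at least $3$. Since the partial trace contracts the trace norm, $\|\sum_kL_kGL_k'^*\|_1\leq\|L\psi\|\|L'\psi\|$. Lemma~\ref{lem:gauss}(i) therefore gives $\|(\cL-\cL_2)G\|_1\leq Cn(\nu/n)^{3/2}$.

\emph{The identity $\cL_2G=\cA G$.} Write $\equiv$ for equality up to a scalar multiple of $G$. Let $\nabla_v$ be the derivative in $x$ along $v$, and $\nabla^Z_S$ the derivative in $Z$ along a symmetric matrix $S$. Then
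\begin{equation}
\label{eq:derivs}
\begin{gathered}
\nabla_vG=\sqrt n\,[Q(v),G],\qquad \nabla_v^2G=n\,[Q(v),[Q(v),G]]=2n\,\cD[Q(v)]G,\\
\nabla^Z_SG\equiv\tfrac12|a^*Sa^*\psi\rangle\langle\psi|+\hc
\end{gathered}
\end{equation}
The relation $a_i\psi=a^*(Ze_i)\psi$ gives
\[
a^*Ba\,\psi=\tfrac12a^*(BZ+ZB^\top)a^*\psi,\qquad
a\bar Ka\,\psi=\bigl(\tr(\bar KZ)+a^*Z\bar KZa^*\bigr)\psi,
\]
and $(\Gamma a)_k\psi=a^*(u_k)\psi$. The anticommutator in $\cD[\Gamma a]$ changes $B_0$ into $B$. With $\dot Z$ as in \eqref{eq:riccati}, we obtain
\[
\cL_2G\equiv\nabla_{V_\gamma(x)}G+\nabla^Z_{\dot Z}G+\sum_k|a^*(u_k)\psi\rangle\langle a^*(u_k)\psi| .
\]
For $v=v(u)$ we have $Q(v)\psi=a^*(u)\psi$ and $Q(v)^2\psi=a^*(u)^2\psi-\langle v,u\rangle\psi$. Therefore
\[
n^{-1}\nabla_v^2G\equiv2|a^*(u)\psi\rangle\langle a^*(u)\psi|+\bigl(|a^*(u)^2\psi\rangle\langle\psi|+\hc\bigr).
\]
The last bracket changes sign when $u$ is replaced by $iu$. So the sum over $k$ above is $\equiv(4n)^{-1}\sum_k(\nabla^2_{v(u_k)}+\nabla^2_{v(iu_k)})G$, which is the second-order part of $\cA G$. Thus $\cL_2G\equiv\cA G$. Both sides have trace zero, so they are equal.
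\end{proof}

\subsection{Real systems}

The noise in \eqref{eq:sde} is complex. If we applied Proposition~\ref{prop:complex} to $\tilde V$, the imaginary part of $X$ could grow exponentially. The extra terms in \eqref{eq:lreal} remove both the squeezing and the imaginary noise.

\begin{prop}
\label{prop:real}
Let $V$ be structured. For $x\in\mathbb R^N$, the matrix $K(x)=\bar\partial\tilde V(x)$ is real and symmetric. Let $\cA$ be the generator of the diffusion on $\mathbb R^N$ given by
\begin{equation}
\label{eq:sdereal}
dX_t=\bigl(V(X_t)-\gamma X_t/2\bigr)\,dt+(4\gamma n)^{-1/2}K(X_t)\,dw'_t .
\end{equation}
Then $\|(\cL_{\mathbb R}-\cA)G_{x,0}\|_1\leq C\gamma^{-1}n^{-1/2}$ for all $x\in\mathbb R^N$ with $\|x\|\leq2$.
\end{prop}

\begin{proof}
The matrix $K$ is a second $\bar\partial$-derivative of a scalar, and $\tilde V$ has real coefficients. This gives the first claim. Conjugate by $W_x$, so that $G=|\Omega\rangle\langle\Omega|$. The commutators $[a_i^*,\,\cdot\,]$ are unchanged by this conjugation. At $Z=0$, the computation in the preceding proof gives
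\begin{equation}
\label{eq:pairs}
\cL G=\nabla_{V(x)-\gamma x/2}\,G+\tfrac12\bigl(|a^*Ka^*\Omega\rangle\langle\Omega|+\hc\bigr)+O(n^{-1/2})
\end{equation}
in trace norm.

Since $V$ is holomorphic, $\bar\partial R(x)=-K$. Since $R$ vanishes on $\mathbb R^N$, we have $R(x)=0$ and $\partial R(x)+\bar\partial R(x)=0$. Hence
\[
R(x+y)=K(y-\bar y)+(\text{terms of degree at least }2),
\]
and the linear part of $\hat R_i$ is $-Q(Ke_i)$. Using $Ga_i^*=0$ and Lemma~\ref{lem:gauss}(i), we find
\[
\tfrac12\sum_i[a_i^*,\hat R_iG]=-\tfrac12|a^*Ka^*\Omega\rangle\langle\Omega|+O(n^{-1/2}).
\]
Together with its adjoint, this cancels the middle term of \eqref{eq:pairs}. Finally, Lemma~\ref{lem:gauss}(i) and \eqref{eq:derivs} give
\[
\frac1{4\gamma}\cD[\hat R]G=\frac1{8\gamma n}\sum_i\nabla_{Ke_i}^2G+O(\gamma^{-1}n^{-1/2}).
\]
The sum on the right is the second-order part of $\cA G$.
\end{proof}

By \eqref{eq:hs}, the martingale in \eqref{eq:sdereal} has total quadratic variation at most $C/(\gamma n)$ per unit time, up to $\tau$.

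\section{Gate-based implementation and proofs}
\label{sec:proofs}

\subsection{The circuit}

The generators \eqref{eq:lcomplex} and \eqref{eq:square} have the form
\begin{equation}
\label{eq:size}
\kappa[\Op(e),\,\cdot\,]+\kappa\,\cD[\Op(A)],
\end{equation}
where $e$ is imaginary-valued, $e$ and $A$ are accessible, and $\kappa=n$ or $\kappa=n/\gamma$, respectively. For any such $\cL$, let $\cL^\Pi$ be obtained by compressing $\Op(e)$ and $\Op(A)$. It is a bounded Lindblad generator on $\fk$, and it preserves the states supported in $\Pi\fk$.

The algorithm has three steps.
\begin{enumerate}[1.]
\item Prepare $\exp(\sqrt n\,Q(x_0)^\Pi)\,\Omega$.
\item Evolve under $\cL^\Pi$ up to time $T$. At each $t_j$, apply $\mathsf E$ and keep the factor $\mathbb C\oplus\cH$ as output.
\item Discard the Fock space register.
\end{enumerate}

\begin{lem}
\label{lem:circuit}
These steps can be carried out to trace norm error $\varepsilon$ with $\mathrm{poly}(n,\kappa,T,J,1/\varepsilon)$ queries and $\mathrm{poly}(n,\kappa,T,J,1/\varepsilon)\log N$ other gates.
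\end{lem}

\begin{proof}
Store $\Pi\fk$ in a counter $m\leq10n$ and $10n$ registers of $\lceil\log_2N\rceil$ qubits. The first $m$ registers hold a symmetric tensor, and the others are blank. The projection $\Sym_m$ is the product over $k\leq m$ of the averages $k^{-1}(I+\sum_{i<k}\mathrm{SWAP}_{ik})$. It therefore has a block encoding with normalization $1$ and $\mathrm{poly}(n)\log N$ gates. We implement \eqref{eq:op} controlled on $m$, after applying $\Sym_m$ and checking the blank registers. Since $c_m\leq C$, this block encodes $\Op(A)^\Pi$ with normalization $C$ and $C$ uses of the coefficients of $A$.

Given a self-adjoint $S$ that is block encoded with normalization $\beta$, one can implement $e^{-itS}$ to error $\eta$ with $O(\beta|t|+\log(1/\eta))$ uses of the encoding \cite{LC,GSLW}. This handles step~1.

For step~2, put $L=\sqrt\kappa\Op(A)^\Pi$ and take a time step $h\leq1/\kappa$. We use a standard dilation (see, e.g., \cite{CW}). Attach an ancilla $\mathbb C\oplus\cK$ in the state $(1,0)$, evolve under $\bigl(\begin{smallmatrix}0&L^*\\L&0\end{smallmatrix}\bigr)$ for time $\sqrt h$, and discard the ancilla. The two blocks of the resulting isometry are
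\[
I-\tfrac h2L^*L+O(h^2\kappa^2)\qquad\text{and}\qquad-i\sqrt h\,L\bigl(I+O(h\kappa)\bigr).
\]
Follow this by $\exp(h\kappa\Op(e)^\Pi)$. The resulting channel differs from $e^{h\cL^\Pi}$ by $O(h^2\kappa^2)$ in diamond norm. Thus $O(J+T^2\kappa^2/\varepsilon)$ steps suffice, on a grid containing the integers and the $t_j$.

On $\cH^{\vee m}$, the map $\mathsf E$ outputs $(1,0)$ with amplitude $\sqrt{n/(n+m)}$. With amplitude $\sqrt{m/(n+m)}$, it moves the last occupied register to the output and lowers the counter. This takes a controlled rotation and controlled swaps.
\end{proof}

\begin{lem}
\label{lem:duhamel}
Let $\cL$ have the form \eqref{eq:size}, and let $(X_t,Z_t)$ be a diffusion started at $(x_0,0)$, with generator $\cA$. Suppose that $\nu(Z_t)\leq\nu\leq n$ and $\|(\cL-\cA)G_{X_t,Z_t}\|_1\leq\eta$ for $t\leq\tau$. Let $X'$ be any random path that equals $X$ on the event $\{\tau>T\}$. Then the output of steps 1--3 differs from $\mathbb E\bigotimes_j\rho_{X'_{t_j}}$ in trace norm by at most
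\[
T\eta+CT\kappa(\nu/n)^3+C(J+1)(\nu/n)^{1/2}+2\,\mathbb P(\tau\leq T).
\]
\end{lem}

\begin{proof}
By Lemma~\ref{lem:gauss}(ii), replacing $\cL$ by $\cL^\Pi$ increases $\eta$ by at most $C\kappa(\nu/n)^3$. Duhamel's formula along $s\mapsto\psi_{sx_0,0}$ and the same lemma show that step~1 prepares $G_{x_0,0}$ to within $Cn^{-2}$.

Let $\mathcal E_t$ be the channel consisting of all operations after time $t$, and consider the random density matrix
\[
S_t=\Bigl(\bigotimes_{t_j\leq t}\rho_{X_{t_j}}\Bigr)\otimes\mathcal E_t(G_{X_t,Z_t}).
\]
Its value at time $0$, before any readout, is the output for the input $G_{x_0,0}$. Its value at time $T$ is $\bigotimes_j\rho_{X_{t_j}}$. The function $\mathcal E_t(G_{x,Z})$ is smooth in $(x,Z)$, and $\partial_t\mathcal E_t=-\mathcal E_t\cL^\Pi$ between readouts. By It\^o's formula, the drift of $S_t$ is the tensor product of a density matrix with $\mathcal E_t((\cA-\cL^\Pi)G_{X_t,Z_t})$. Channels contract the trace norm, so this drift has norm at most $\eta+C\kappa(\nu/n)^3$. By Lemma~\ref{lem:gauss}(iii), each readout makes $S_t$ jump by at most $C(\nu/n)^{1/2}$. Stop at $\tau\wedge T$ and take expectations. On $\{\tau\leq T\}$, use that two density matrices are at distance at most $2$.
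\end{proof}

\subsection{Proof of Theorem~\ref{thm:main} for structured fields and class (V3)}
\label{sec:proof1}

This case includes class (V1). Choose
\[
\gamma=\frac{\delta}{2T},\qquad n=\bigl\lceil C(T+J)^2\gamma^{-9}\varepsilon^{-2}\bigr\rceil,
\]
and let $X$ be the diffusion of Proposition~\ref{prop:complex} or~\ref{prop:real}, with martingale part $M$. In the second case $Z_t=0$ and $\nu=1$. By Doob's inequality,
\[
\mathbb P\Bigl(\sup_{t\leq\tau\wedge T}\|M_t\|>\delta/2\Bigr)\leq\frac{CT}{\gamma^4n\delta^2}\leq\frac\varepsilon{16}.
\]
The damping contributes at most $\gamma T=\delta/2$ to the integral equation. Outside the exceptional event, $X$ is therefore a $\delta$-orbit on $[0,\tau\wedge T]$. By \eqref{eq:bounded} it stays in the unit ball, so $\tau>T$.

With our choice of $n$, the first three terms in Lemma~\ref{lem:duhamel} add up to at most $\varepsilon/4$. On the exceptional event, replace $X$ by the exact solution. The result is a random $\delta$-orbit, and the exceptional event contributes at most $\varepsilon/4$ to the error in total. Lemma~\ref{lem:circuit}, applied with error $\varepsilon/2$, completes the proof. \qed

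\subsection{Proof of Theorem~\ref{thm:main} for class (V2)}
\label{sec:proof2}

We reduce to the structured case by gradient descent on the residual of a trajectory. This is a classical way to improve a given pseudo-orbit \cite{RJ}. Here we let the time horizon grow during the descent, which keeps the residual small without any hyperbolicity.

\subsubsection{Trajectory space}

Choose $h\leq c\delta/T$ with $1/h$ an integer of size $O(T/\delta)$, and let $m=T/h$. Let $f_j(y)=y+hV(y)$, with the coefficients of $V$ taken at time $jh$. We use the following fact about Euler's method.
\begin{enumerate}
\item[($*$)] Suppose that $\|y_j\|\leq4$ for $j\leq k$, that $\|y_0-x_0\|\leq h^2$, and that $\|y_{j+1}-f_j(y_j)\|\leq h^2$ for $j<k$. Then the polygon through the points $(jh,y_j)$ is a $\delta$-orbit on $[0,kh]$.
\end{enumerate}
Indeed, the residuals contribute at most $(m+1)h^2$ to the integral equation, and the variation of $V$ along the edges contributes at most $CTh$.

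Let $\chi(u)=\min(1,\max(0,u))$. For $s\in[0,m]$ and $Y=(y_0,\ldots,y_m)$, define
\[
\mathcal G_s(Y)=\Bigl(y_0-x_0,\ \bigl(y_{j+1}-\chi(s-j)f_j(y_j)\bigr)_{0\leq j<m}\Bigr).
\]
Put $\varpi=4\sqrt{m+1}$ and
\[
\Psi_s(\xi)=\beta^{-1}\mathcal G_s(\varpi\xi),\qquad F_s=-D\Psi_s^\top\Psi_s .
\]
The blocks of $F_s$ are linear combinations of compositions of $V$, its adjoint model, and coordinate projections. Hence we can choose $\beta=\mathrm{poly}(m)$ so that $\Psi_s$ and $F_s$ are real and accessible, and so that $F_s(\xi)$ is $1$-Lipschitz in $s$ for $\|\xi\|\leq2$. Each of the new block encodings takes $\mathrm{poly}(m)$ queries and $\mathrm{poly}(m)\log N$ gates. The field $F_s$ is structured, with $P=0$.

For a large integer $\ell$, consider the auxiliary system
\begin{equation}
\label{eq:aux}
\dot\xi=F_{\lfloor t\rfloor/\ell}(\xi),\qquad 0\leq t\leq\ell m,\qquad \xi_0=\varpi^{-1}(x_0,0,\ldots,0).
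\end{equation}
Note that $\Psi_0(\xi_0)=0$.

\subsubsection{The residual stays small}

Let $\Xi$ be any $\ell^{-1}$-orbit of \eqref{eq:aux}. Put $s=t/\ell$ and
\[
\xi(t)=\xi_0+\int_0^tF_{\lfloor u\rfloor/\ell}(\Xi_u)\,du,\qquad (y_0,\ldots,y_m)=\varpi\xi(t).
\]
As long as $\max_j\|y_j\|\leq3$, we have $\|\xi\|\leq3/4$, $\|\Xi\|\leq1$, and $\dot\xi=F_s(\xi)+O(\ell^{-1})$.

Suppose that $k<s<k+1$. Then $y_{k+1}$ occurs in only one component of $\mathcal G_s$, and this is also the only component that varies with $s$. Therefore $\partial_s\Psi_s(\xi)=-D\Psi_s(\xi)b$, where $b$ equals $\varpi^{-1}f_k(y_k)$ in block $k+1$ and is zero elsewhere. Since $\|b\|\leq C$,
\begin{align*}
\frac d{dt}\,\frac12\|\Psi_s(\xi)\|^2
&=\bigl\langle D\Psi_s^\top\Psi_s,\ \dot\xi-b/\ell\bigr\rangle\\
&\leq-\|F_s(\xi)\|^2+\frac C\ell\|F_s(\xi)\|\leq\frac C{\ell^2}.
\end{align*}
Integration gives $\|\mathcal G_s(\varpi\xi)\|\leq C\beta\sqrt{m/\ell}$. Choose $\ell=\mathrm{poly}(m)$ so that both this bound and $C\varpi/\ell$ are at most $h^2/2$.

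By ($*$) and \eqref{eq:bounded}, we have $\|y_j\|\leq1$ for $j\leq k$. It follows that $\|y_{k+1}\|\leq2$, and that $\|y_j\|\leq h^2$ for $j>k+1$. So the bound $3$ is never reached. In particular, \eqref{eq:aux} satisfies \eqref{eq:bounded} with $\ell^{-1}$ in place of $\delta$. At the final time, $\|\mathcal G_m(\varpi\Xi_{\ell m})\|\leq h^2$. By ($*$), the polygon $X$ through the blocks of $\varpi\Xi_{\ell m}$ is a $\delta$-orbit of $V$ on $[0,T]$.

\subsubsection{Readout}

By Section~\ref{sec:proof1}, we can prepare polynomially many copies of $\rho_{\Xi_{\ell m}}$, for one random $\ell^{-1}$-orbit $\Xi$, to within $\varepsilon/2$. We have $X_{t_j}=\varpi S_j\Xi_{\ell m}$, where the contraction $S_j$ takes a convex combination of two adjacent blocks. The contraction $(z_0,z)\mapsto(z_0/\varpi,S_jz)$ sends $(1,\Xi_{\ell m})$ to $(1,X_{t_j})/\varpi$. Used as a measurement operator, it succeeds with probability at least $1/(2\varpi^2)$, and then leaves the state $\rho_{X_{t_j}}$. With $\lceil2\varpi^2\log(4J/\varepsilon)\rceil$ copies for each $j$, all $J$ conversions succeed except with probability $\varepsilon/4$. \qed

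\subsection{Proof of Theorem~\ref{thm:forced}}
\label{sec:proof3}

Add $\sigma^2n\sum_{k\leq r}\cD[Q(e_k)]$ to $\cL_{\mathbb R}$. The result has the form \eqref{eq:size} with $\kappa=n/\gamma+rn^2$. By \eqref{eq:derivs}, the new term adds exactly $\sigma\Pi_r\,dw$ to \eqref{eq:sdereal}, with $w$ independent of $w'$. Let $X$ be the resulting diffusion. The bound in Lemma~\ref{lem:duhamel} is at most
\begin{equation}
\label{eq:forcederr}
C\bigl(T(\gamma^{-1}+r)+J\bigr)n^{-1/2}+2\,\mathbb P(\tau\leq T).
\end{equation}

We compare $X$ with $Y$ by a coupling of the kind used in \cite{Hairer}. Let
\[
d\hat Y=V(\hat Y)\,dt+\lambda\,1_{\{t<\tau'\}}\Pi_r(X-\hat Y)\,dt+\sigma\Pi_r\,dw,\qquad\hat Y_0=x_0,
\]
where $\tau'$ is the first time at which $X$ or $\hat Y$ has norm $2$. Put $\Delta=X-\hat Y$. Before $\tau'$, the hypothesis gives $\langle\Delta,V(X)-V(\hat Y)\rangle\leq\lambda\|\Pi_r\Delta\|^2$. Hence the drift of $\|\Delta\|^2$ is at most $\theta/T$, where $\theta=CT(\gamma+1/(\gamma n))$. For $\zeta\in(0,1)$, the maximal inequality for nonnegative supermartingales gives
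\[
\mathbb E\|\Delta_{t\wedge\tau'}\|^2\leq\theta\quad(t\leq T),\qquad
\mathbb P\Bigl(\sup_{t\leq\tau'\wedge T}\|\Delta_t\|>\zeta\Bigr)\leq\theta/\zeta^2 .
\]
The extra drift of $\hat Y$ is bounded and lies in the range of $\Pi_r$. By Girsanov's theorem, the relative entropy of the law of $\hat Y$ with respect to the law of $Y$ is at most $\lambda^2\theta T/(2\sigma^2)$. By Pinsker's inequality, their total variation distance is at most $\omega=\lambda\sqrt{\theta T}/(2\sigma)$.

Outside an event of probability $p_*+\omega+\theta/\zeta^2$, the process $\hat Y$ stays in the unit ball and $\|\Delta\|\leq\zeta$ up to $\tau'\wedge T$. In that case $\tau\geq\tau'>T$. The map $x\mapsto\rho_x$ is Lipschitz. So the total error is at most the first term of \eqref{eq:forcederr} plus
\[
4(p_*+\omega+\theta/\zeta^2)+CJ\zeta+2\omega .
\]
Choose $\zeta=c\varepsilon/J$, then $\gamma$ polynomially small, then $n$ polynomially large, and apply Lemma~\ref{lem:circuit}. \qed

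\subsection{Proofs of Corollary~\ref{cor:bqp} and Proposition~\ref{prop:lower}}
\label{sec:proof4}

The number $\langle x,Ox\rangle$ is the ratio of the expectations of $0\oplus O$ and $1\oplus0$ in $\rho_x$, and the denominator is at least $1/2$ on the unit ball. A constant number of copies of $\rho_{X_T}$ therefore decides the problem, and Theorem~\ref{thm:main} supplies them. Conversely, a quantum circuit is a system of class (V3) with $H=\langle x,H_kx\rangle$ on $[k,k+1)$, where $e^{-iH_k}$ is the $k$th gate. Start it at $x_0=\frac12|0\rangle$. Its $\delta$-orbits are within $CT\delta$ of the exact orbit. The promise thus holds for $\delta=c/T$, once the error probability of the circuit has been reduced to $1/10$. This proves Corollary~\ref{cor:bqp}.

For Proposition~\ref{prop:lower}, take $V(x)=(-x_2^2,x_1x_2)$. On the circle of radius $1/2$, the polar angle satisfies $\tan(\theta_t/2)=e^{t/2}\tan(\theta_0/2)$. The initial conditions with $\tan(\theta_0/2)=0$ and $\tan(\theta_0/2)=e^{-T/2}$ arrive at $(\frac12,0)$ and $(0,\frac12)$ at time $T$. The encodings of these two points differ by $6/5$ in trace norm. Since $V$ is $2$-Lipschitz on the unit ball, every $\delta$-orbit stays within $\delta e^{2T}=1/100$ of the exact orbit. So \eqref{eq:bounded} holds, and the two outputs differ by at least $1/2$. The two initial conditions have block encodings at distance $O(e^{-T/2})$, so each query increases the distance between the two computations by $O(e^{-T/2})$. At least $ce^{T/2}$ queries are needed. \qed

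\section{Examples}
\label{sec:examples}

In each example, space and time are rescaled to meet the normalizations of Section~\ref{sec:prelims}.

\subsection{Stepanoff flow and Lorenz 63 system}

Both test systems of \cite{Source} are of class (V1). In the flat embedding of the torus in $\mathbb R^4$, the Stepanoff field is $(-\omega_1x_2,\omega_1x_1,-\omega_2x_4,\omega_2x_3)$, where
\[
\omega_2=\alpha(1-x_1x_3-x_2x_4),\qquad\omega_1=\omega_2+(1-\alpha)(1-x_3).
\]
It preserves the norm, so we may take $\Psi=0$. For the Lorenz 63 system with parameters $(\beta,\rho,\sigma)$, shifting the third coordinate by $\rho+\sigma$ gives
\[
\langle x,V(x)\rangle=-\sigma x_1^2-x_2^2-\beta x_3^2-\beta(\rho+\sigma)x_3 .
\]
These small systems serve only to show that the hypotheses allow chaos.

\subsection{Systems of fluid type}

Let $V(x)=V_0+V_1x+V_2x^{\otimes2}$, where $\langle x,V_2x^{\otimes2}\rangle=0$ on $\mathbb R^N$ and $S=-(V_1+V_1^\top)/2\geq0$. Galerkin truncations of the Euler and Navier--Stokes equations have this form. Condition (V1) holds with $\Psi(x)=S^{1/2}x$, whatever the ratio of nonlinearity to dissipation.

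No separate access to $S^{1/2}$ is needed. Normalize $V_1$ to $1$, and choose an even real polynomial $g$ of degree $\mathrm{poly}(T/\delta)$ with $|g|\leq1$ and $|g(u)^2-u|\leq\delta/(4T)$ on $[0,1]$. Then $g(S)$ has a block encoding with $O(\deg g)$ queries \cite{GSLW}. If we replace $S$ by $g(S)^2$, every $\delta/2$-orbit of the new field is a $\delta$-orbit of $V$.

\subsection{Sparse networks and nonlinear Schr\"odinger equations}

Suppose that each equation contains boundedly many monomials, and each variable occurs in boundedly many of them, with computable positions and values. Then the coefficients of $V$ and of its adjoint model are sparse, so (V2) holds. This covers polynomial reaction--diffusion systems on graphs of bounded degree, including linearly unstable ones.

Class (V3) contains the Hartree and discrete Gross--Pitaevskii equations, for which $H=\langle x,H_1x\rangle+\langle x^{\otimes2},H_2x^{\otimes2}\rangle$. They may be interleaved with ordinary gates. With exact evolution, such equations solve unstructured search in time polylogarithmic in $N$ \cite{AL,CY}. By Corollary~\ref{cor:bqp}, no polynomial-time algorithm built from them can go beyond $\mathsf{BQP}$ if its answer must survive arbitrary errors of inverse polynomial size.

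\section{Discussion}
\label{sec:discussion}

For the classes studied here, the exponential cost of simulating chaos on a quantum computer comes from the demand for an exact orbit. Pseudo-orbits can be sampled in polynomial time, because the comparison with the classical system is made between probability laws. The Lyapunov exponents affect which pseudo-orbit is produced, but they do not amplify the trace norm error in Lemma~\ref{lem:duhamel}.

The results have several limits. The polynomials are of high degree, and we have not tried to optimize them. The cost depends on the norms of the state and of the coefficient tensors, which may grow with the resolution when a partial differential equation is discretized. The theorems therefore do not by themselves give a speedup for turbulence. Whether a pseudo-orbit is shadowed by a true orbit, or has the statistics of a physical measure, depends on the dynamics, just as it does in classical computation. Theorem~\ref{thm:forced} gives the correct statistics in one setting, but it does not cover the white noise in all $N$ coordinates that is studied in \cite{B3}. Finally, we do not know whether Theorem~\ref{thm:main} holds for every accessible field that satisfies \eqref{eq:bounded}.

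\end{document}
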